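\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rmax}{R_{\mathrm{max}}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\qed\medskip}

\begin{document}

\title[Convex functions and ancient solutions]{Convex functions and ancient three-dimensional Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Brendle, conjectured by Perelman, states that the shrinking cylinder, its quotients, and the Bryant soliton are the only noncompact ancient $\kappa$-solutions in dimension $3$.

We give a short proof. We evolve Busemann functions by the heat equation, and show that suitable multiples of their Hessians converge to the Ricci tensor. This reduces the theorem directly to the previously known case of steady gradient Ricci solitons.
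\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Perelman \cite{Perelman1} discovered that, when a Ricci flow on a closed three-manifold becomes singular, the regions of high curvature look like pieces of ancient $\kappa$-solutions. By an ancient $\kappa$-solution we mean a non-flat Ricci flow on a connected manifold, defined for $t \in (-\infty,t_*]$, whose time slices are complete, have bounded nonnegative sectional curvature, and are $\kappa$-noncollapsed at all scales. Perelman conjectured that the Bryant soliton is the only noncompact example with positive curvature in dimension $3$. Brendle proved this, first for steady solitons \cite{Brendle1} and later in general \cite{Brendle2}.

In this paper, we give a short derivation of the general case from the soliton case. We will prove the following statement without using any result of \cite{Brendle2}:

\begin{theorem}
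\label{thm.soliton}
Let $(M,g(t))$ be a noncompact ancient $\kappa$-solution of dimension $3$ whose sectional curvature is positive. Then the heat equation $\partial_t f = \Delta f$ has a solution on the whole spacetime with $D^2 f = \Ric$. In particular, every time slice is a steady gradient Ricci soliton.
\end{theorem}

We take the classification of solitons as known, as does \cite{Brendle2}:

\begin{theorem}[S.~Brendle \cite{Brendle1}, Theorem 1.1]
\label{thm.bryant}
Up to scaling, the Bryant soliton is the only complete, non-flat, $\kappa$-noncollapsed steady gradient Ricci soliton of dimension $3$.
\end{theorem}

Together, these two statements give the main theorem of \cite{Brendle2}:

\begin{theorem}
\label{thm.main}
Up to scaling and isometry, a noncompact ancient $\kappa$-solution of dimension $3$ is a family of shrinking cylinders, a quotient of such a family, or the Bryant soliton.
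\end{theorem}

Indeed, suppose first that the sectional curvature vanishes somewhere. Then the universal cover is a family of shrinking cylinders. This is a standard consequence of the strict maximum principle \cite{Hamilton1} and the classification of two-dimensional $\kappa$-solutions; see \cite{Perelman1}, Corollary 11.3, and \cite{Morgan-Tian}, Chapter 9. If the sectional curvature is positive, then every time slice is a Bryant soliton by Theorems \ref{thm.soliton} and \ref{thm.bryant}, and the flow is the associated self-similar solution by the uniqueness theorem in \cite{Chen-Zhu}.

We briefly discuss earlier work. The proof in \cite{Brendle2} has two parts. The first treats rotationally symmetric solutions, by means of barriers built from singular solitons and a spectral analysis of the neck. The second establishes rotational symmetry, by means of the Neck Improvement Theorem. Bamler and Kleiner \cite{Bamler-Kleiner} gave another proof of the second part, which relies on the first part and on their stability theory for singular Ricci flows. The compact case is treated in \cite{Brendle-Daskalopoulos-Sesum}, and higher dimensions in \cite{Brendle-Naff}. Bamler and Lai \cite{Bamler-Lai} recently derived asymptotic expansions of arbitrary order for asymptotically cylindrical flows, and classified the $\kappa$-solutions whose linear mode dominates. Chan and Lai \cite{Chan-Lai} approach the uniqueness of the Bryant soliton through the positive mass theorem.

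The argument closest to ours is due to Li, Qu, Song, and Wu (\cite{Li-Qu-Song-Wu}, Theorem 1.2). For a class of four-dimensional $\kappa$-solutions, they also obtain the soliton equation by comparing the Ricci tensor with the Hessian of a solution of the heat equation. Their proof starts from the expansions in \cite{Bamler-Lai} and uses curvature-weighted integral estimates. In our proof, convexity takes the place of the expansions, and we need no rate of convergence to the cylinder. Two further ideas are borrowed. Ni \cite{Ni} evolved Busemann functions by the heat equation along a Ricci flow, and showed that they remain convex. Brendle \cite{Brendle1} combined the Anderson-Chow estimate \cite{Anderson-Chow} with a blow-down to the cylinder to show that, on a soliton, a decaying solution of the Lichnerowicz equation is a multiple of the Ricci tensor.

Here is an outline of the proof of Theorem \ref{thm.soliton}. The Ricci tensor satisfies the parabolic Lichnerowicz equation
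\begin{equation}
\label{lich}
\partial_t h_{ik} = \Delta_L h_{ik} := \Delta h_{ik} + 2 R_{ijkl} \, h^{jl} - \Ric_i^l \, h_{kl} - \Ric_k^l \, h_{il}.
\end{equation}
So does the Hessian of every solution of the heat equation (see e.g.\ \cite{Bamler-Kleiner}, Lemma 2.1). We want to make these two solutions coincide. We measure a solution $h$ at time $-T$ by a weighted supremum $\|h\|_T$ of $|h|/R$. In Section \ref{sec.max}, we show that $\|h\|_T$ controls $h$ at all later times, with a constant independent of $T$. In Section \ref{sec.cyl}, we show that a nonnegative ancient solution on the cylinder is a multiple of the Ricci tensor if it grows slowly. In Section \ref{sec.convex}, we solve the heat equation starting from a Busemann function in the distant past. The Hessian is nonnegative and has norm at most $CT^{1/2}$. From this we find a large scale beyond which the norm grows no faster than $T^{2/3}$. In Section \ref{sec.proof}, we blow down at that scale, in the spirit of \cite{Simon}. There the normalized Hessian is close to a multiple of the Ricci tensor, and the estimate of Section \ref{sec.max} carries this information forward to any fixed point in spacetime.

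The facts about $\kappa$-solutions that we use are stated in Appendix \ref{app.known}; they are inputs to \cite{Brendle2} as well. Appendix \ref{app.ac} contains a short proof of the Anderson-Chow estimate in the case we need.

\section{A weighted maximum principle}
\label{sec.max}

From now on, $(M,g(t))$ is a solution as in Theorem \ref{thm.soliton}. We translate time so that $t \in (-\infty,-1]$, and we put $\Rmax(t) = \sup_M R(\cdot,t)$. Let $q$ be the point given by Theorem \ref{neck.stability}, and let $d(x,t) = d_{g(t)}(q,x)$. Unless indicated otherwise, $C$ and $c$ are positive constants which depend only on the flow and on $q$. Theorem \ref{neck.stability} implies $c \leq (-t) R(q,t) \leq C$. Hence, by \eqref{local.bound},
\begin{equation}
\label{near.q}
R \leq C T^{-1} \quad \text{on } B_{g(-T)}(q,c\sqrt{T}) \times (-\infty,-T], \quad \text{for all } T \geq 1.
\end{equation}

We will work with the operator
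\[P = \partial_t - \Delta - 2R^{-1} \langle \nabla R,\nabla \, \cdot \, \rangle.\]
Since $(\partial_t-\Delta) R = 2|\Ric|^2$, every smooth function $\phi$ satisfies
\begin{equation}
\label{conjugation}
P \Big( \frac{\phi}{R} \Big) = \frac{1}{R} \, \Big( (\partial_t-\Delta)\phi - \frac{2|\Ric|^2}{R} \, \phi \Big).
\end{equation}
If $h$ solves \eqref{lich}, then $|h|/R$ is a subsolution for $P$ by Theorem \ref{anderson.chow}. Our aim is to construct a barrier which grows like $d^2$. The drift term in $P$ causes an error of order $R^{1/2}$, which we will absorb using the function
\[\sigma_A = \big( R^{-1} + A \, \Rmax(t)^{-1} \big)^{1/2}.\]
Note that $R^{-1/2} \leq \sigma_A \leq (1+A)^{1/2} R^{-1/2}$ for $A > 0$.

\begin{lemma}
\label{sublinear}
For each $\varepsilon>0$, there is a constant $A>0$ such that $|\nabla \sigma_A| \leq \varepsilon$ on all of spacetime. Moreover,
\begin{equation}
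\label{radius}
R^{-1/2} \leq \varepsilon d + C(\varepsilon) \sqrt{-t}.
\end{equation}
\end{lemma}

\pf
We have
\[|\nabla \sigma_A| = \frac{1}{2} \, \Big( 1+\frac{AR}{\Rmax} \Big)^{-1/2} R^{-3/2} \, |\nabla R|.\]
At the center of a sufficiently fine neck, $R^{-3/2} |\nabla R| \leq \varepsilon$. At all other points, $R^{-3/2} |\nabla R| \leq C$ by Theorem \ref{derivative.estimates}, and $R/\Rmax \geq c(\varepsilon)$ by Proposition \ref{cap.curvature}. So the first claim holds for large $A$. It implies $R^{-1/2} \leq \sigma_A \leq \varepsilon d + \sigma_A(q,t)$, which gives \eqref{radius}.
\epf

We say that $P\Phi \geq a$ holds at $(x_0,t_0)$ \emph{in the barrier sense} if, for each $\delta>0$, there is a smooth function $\tilde\Phi$ defined near $(x_0,t_0)$ such that $\tilde\Phi \geq \Phi$ for $t \leq t_0$, while $\tilde\Phi = \Phi$ and $P\tilde\Phi \geq a-\delta$ at $(x_0,t_0)$.

\begin{proposition}
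\label{barrier}
There is a continuous function $\Phi \geq 0$ on $M \times (-\infty,-1]$ such that $P\Phi \geq -1$ in the barrier sense and $\Phi \leq d^2 \leq C (\Phi-t)$.
\end{proposition}

\pf
Fix $A$ so that $\sigma := \sigma_A$ satisfies $|\nabla \sigma| \leq \frac{1}{4}$. Given $(x_0,t_0)$, let $\tilde\sigma = (R^{-1} + A \, \Rmax(t_0)^{-1})^{1/2}$. Since $\Rmax$ is nondecreasing, $\tilde\sigma \leq \sigma$ for $t \leq t_0$, with equality at time $t_0$. Taking $\phi=1$ in \eqref{conjugation} gives
\[2\tilde\sigma \, P\tilde\sigma - 2|\nabla \tilde\sigma|^2 = P(R^{-1}) = -\frac{2|\Ric|^2}{R^2} \leq -\frac{2}{3}.\]
Thus $P\tilde\sigma \leq -\frac{1}{4\tilde\sigma}$ at time $t_0$. This shows that
\[P(-\sigma) \geq c R^{1/2}\]
in the barrier sense.

Next, we apply Lemma \ref{distance} with $r = c\sqrt{-t}$, using \eqref{near.q}. An upper barrier for $d$ has gradient of length at most $1$ at the point of contact. Since $|\nabla R| \leq CR^{3/2}$, we obtain
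\[Pd \geq -C(-t)^{-1/2} - CR^{1/2}\]
in the barrier sense wherever $d \geq \sqrt{-t}$. Hence, if $K \geq 2$ is large enough, the function
\[\psi = d - K\sigma - K\sqrt{-t}\]
satisfies $P\psi \geq 0$ in the barrier sense wherever $\psi \geq 0$. The upper barriers $\tilde\psi$ satisfy $|\nabla \tilde\psi| \leq 1+\frac{K}{4} \leq K$ at the point of contact.

We define $\Phi = \frac{1}{2K^2} \max\{\psi,0\}^2$. Near a point where $\psi<0$, this function vanishes. At a point where $\psi \geq 0$, we use $\frac{1}{2K^2} \tilde\psi^2$ as an upper barrier. The identity $P(\tilde\psi^2) = 2\tilde\psi \, P\tilde\psi - 2|\nabla \tilde\psi|^2$ then gives $P\Phi \geq -1$.

Clearly, $\Phi \leq d^2$. With $A$ and $K$ now fixed, we apply \eqref{radius} with a small $\varepsilon$ to get $K\sigma \leq \frac{1}{2} d + C\sqrt{-t}$. Therefore $d \leq 2\psi + C\sqrt{-t}$, and so $d^2 \leq C(\Phi-t)$.
\epf

\begin{definition}
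For $T \geq 1$ and a time-dependent symmetric $(0,2)$-tensor $h$, we put
\[\|h\|_T = \sup_{M \times \{-T\}} \Big( 1+\frac{d^2}{T} \Big)^{-1} \, \frac{|h|}{R}.\]
\end{definition}

By \eqref{radius}, this is finite if $h$ is bounded.

\begin{proposition}
\label{max.principle}
Every bounded solution $h$ of \eqref{lich} on $M \times [-T,-1]$ satisfies
\[\frac{|h|}{R} \leq C \, \|h\|_T \, \Big( 1+\frac{d^2}{T} \Big) \quad \text{on } M \times [-T,-1].\]
The constant $C$ does not depend on $h$ or $T$.
\end{proposition}

\pf
Let $w = |h|/R$. By Proposition \ref{barrier}, we have $w \leq C_1 \|h\|_T \, (1+\Phi/T)$ at time $-T$, where $C_1$ depends only on the flow. For $a > C_1 \|h\|_T$, let
\[W = a \, \Big( 1+\frac{\Phi+2(t+T)}{T} \Big).\]
Then $w < W$ at time $-T$, and $PW \geq a/T$ in the barrier sense. Since $h$ is bounded, \eqref{radius} shows that $w = o(d^2)$ at spatial infinity, uniformly for $t \in [-T,-1]$. Hence $w<W$ outside a compact subset of $M \times [-T,-1]$.

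If $w-W$ is positive somewhere, it attains a positive maximum at a point $(x_0,t_0)$ with $t_0>-T$. Near this point, $w$ is positive and therefore smooth. Choose an upper barrier $\tilde W$ with $P\tilde W>0$ at $(x_0,t_0)$. Then $w-\tilde W$ has a local maximum at $(x_0,t_0)$ among points with $t \leq t_0$. This gives $Pw \geq P\tilde W > 0$ at that point, contradicting Theorem \ref{anderson.chow}. Thus $w \leq W \leq a(3+d^2/T)$, and we let $a$ tend to $C_1 \|h\|_T$.
\epf

\section{Nonnegative solutions on the cylinder}
\label{sec.cyl}

In this section, the background is the cylinder $S^2 \times \mathbb{R}$ with the metrics
\[\bar g(t) = (-2t) \, g_{S^2} + dz \otimes dz, \qquad t \leq -1.\]
Its Ricci tensor is $g_{S^2}$, and its scalar curvature is $(-t)^{-1}$. We consider the growth condition
\begin{equation}
\label{growth}
|v| \leq C (-t)^{-1} (z^2-t)^{2/3}.
\end{equation}

\begin{lemma}
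\label{vanishing}
Let $v \geq 0$ be a continuous function on $S^2 \times \mathbb{R} \times (-\infty,-1]$ satisfying \eqref{growth}. Suppose that, on the set $\{v>0\}$, the function $v$ is smooth and $\partial_t v \leq \Delta v$. Then $v=0$.
\end{lemma}

\pf
The function $CT^{-4/3}(z^2+2t+3T)$ solves the heat equation and is positive for $t \geq -T$. It lies above $v$ at time $-T$, and it grows faster than $v$ as $|z| \to \infty$. By the maximum principle, it lies above $v$ for all $t \geq -T$. Now let $T \to \infty$.
\epf

\begin{proposition}
\label{liouville}
Let $h$ be a solution of \eqref{lich} on $S^2 \times \mathbb{R} \times (-\infty,-1]$ which is nonnegative definite and satisfies \eqref{growth}. Then $h = \lambda \, g_{S^2}$ for some constant $\lambda$.
\end{proposition}

\pf
Write $h = \omega \, g_{S^2} + \chi$, where the restriction $\chi^\top$ of $\chi$ to $TS^2$ is tracefree. The tensor $g_{S^2}$ is parallel and satisfies $\Delta_L g_{S^2}=0$, and $\chi$ is orthogonal to it. Since the zeroth order part of $\Delta_L$ is symmetric, \eqref{lich} splits into
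\[\partial_t \omega = \Delta \omega, \qquad \partial_t \chi = \Delta_L \chi.\]
On the cylinder, $R_{ijkl} \, \chi^{ik} \chi^{jl} = -(-2t)^{-1} |\chi^\top|^2 \leq 0$. By \eqref{kato}, Lemma \ref{vanishing} applies to $|\chi|$. Hence $\chi=0$.

It remains to consider $\omega$, which satisfies $0 \leq \omega \leq C(z^2-t)^{2/3}$. Let $Y$ be a nonconstant spherical harmonic, so that $\Delta_{S^2} Y = -\mu Y$ with $\mu \geq 2$. The function $(-t)^{-\mu/2} \int_{S^2} \omega Y \, d\mathrm{vol}_{g_{S^2}}$ solves the one-dimensional heat equation and satisfies \eqref{growth}. It vanishes by Lemma \ref{vanishing}, applied to its absolute value. Thus $\omega$ depends only on $z$ and $t$.

Interior estimates on parabolic balls of large radius $r$ give $|\omega_{zz}| \leq Cr^{-2} r^{4/3}$ at any fixed point. Therefore $\omega_t = \omega_{zz} = 0$, and $\omega = \lambda + \lambda' z$ for two constants $\lambda$ and $\lambda'$. Since $\omega \geq 0$, we have $\lambda'=0$.
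\epf

The sign condition was used only to exclude $z \, g_{S^2}$. It plays the same role as the monotonicity of the radius in Section 3 of \cite{Brendle2}, which excludes the neutral mode.

\section{Convex solutions of the heat equation}
\label{sec.convex}

We return to $(M,g(t))$. For each integer $k \geq 1$, we choose a ray $\gamma_k$ in $(M,g(-2k))$ starting at $q$, and consider its Busemann function
\[b_k(x) = \lim_{s \to \infty} \big( s - d_{g(-2k)}(x,\gamma_k(s)) \big).\]
This function is convex and $1$-Lipschitz, and $b_k(q)=0$. Moreover, every point of $M$ is the starting point of a ray along which $b_k$ increases with unit speed (cf.\ \cite{Cheeger-Gromoll}). The next lemma is essentially contained in \cite{Ni}; we include a proof.

\begin{lemma}
\label{existence}
There is a continuous function $u_k$ on $M \times [-2k,-1]$ which equals $b_k$ at time $-2k$, is a smooth solution of the heat equation for $t>-2k$, and satisfies
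\[|\nabla u_k| \leq 1, \qquad 0 \leq D^2 u_k \leq C \, \big( R^{1/2} + (t+2k)^{-1/2} \big) \, g.\]
The constant $C$ does not depend on $k$.
\end{lemma}

\pf
We first smooth $b_k$ as in \cite{Greene-Wu}. Using the metric $g(-2k)$, let
\[b^\varepsilon(x) = \int_{T_x M} b_k(\exp_x(\varepsilon v)) \, \eta(v) \, dv,\]
where $\eta \geq 0$ is smooth, radial, supported in the unit ball, and has integral $1$. Then $|b^\varepsilon-b_k| \leq \varepsilon$. The metric has bounded geometry, by Shi's estimates and noncollapsing. So, for small $\varepsilon$, the function $b^\varepsilon$ is smooth and its derivatives of every positive order are bounded.

Let $\gamma$ be a unit-speed geodesic, and let $v$ be a parallel field along $\gamma$ with $|v| \leq 1$. By the Jacobi equation and its derivative, the curve $\alpha(s) = \exp_{\gamma(s)}(\varepsilon v(s))$ satisfies $|\alpha'| \leq 1+C(k)\varepsilon$ and $|D_s \alpha'| \leq C(k)\varepsilon$. Comparing $\alpha$ with its tangent geodesics, and using that $b_k$ is convex and $1$-Lipschitz, we see that $(b_k \circ \alpha)'' \geq -C(k)\varepsilon$ in the weak sense. Integration over $v$ gives
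\[|\nabla b^\varepsilon| \leq 1+C(k)\varepsilon, \qquad D^2 b^\varepsilon \geq -C(k)\varepsilon \, g.\]

Let $u^\varepsilon$ be the solution of the heat equation with initial value $b^\varepsilon$ for which $u^\varepsilon-b^\varepsilon$ is bounded, together with all its derivatives. Since $(\partial_t-\Delta)|\nabla u^\varepsilon|^2 = -2|D^2 u^\varepsilon|^2$, the gradient bound is preserved. The Hessian $h = D^2 u^\varepsilon$ solves \eqref{lich}. If $h$ is diagonal at a point, with smallest eigenvalue $h_{11}$, then $R_{1j1l} \, h^{jl} \geq \Ric_{11} h_{11}$ at that point, because the sectional curvature is nonnegative. The maximum principle for tensors therefore gives $D^2 u^\varepsilon \geq -C(k)\varepsilon \, g$ for all $t \in [-2k,-1]$, with a larger constant $C(k)$.

Finally, $|u^\varepsilon-u^{\varepsilon'}| \leq \varepsilon+\varepsilon'$ by the maximum principle. As $\varepsilon \to 0$, the functions $u^\varepsilon$ thus converge uniformly to a solution $u_k$ with $|\nabla u_k| \leq 1$ and $D^2 u_k \geq 0$. For the upper bound at a point $(x,t)$, we apply interior estimates to $du_k$ on a backward parabolic ball of radius $c \min\{R(x,t)^{-1/2},(t+2k)^{1/2}\}$. The curvature on this ball is controlled by \eqref{local.bound}.
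\epf

By Lemma \ref{existence}, we have $|D^2 u_k|/R \leq C (R^{-1/2} + T^{-1/2} R^{-1})$ at time $-T$, provided that $1 \leq T \leq k$. Together with \eqref{radius}, this gives a constant $C_0$ such that
\begin{equation}
\label{a.priori}
\|D^2 u_k\|_T \leq C_0 \, T^{1/2} \quad \text{for } 1 \leq T \leq k.
\end{equation}

\begin{lemma}
\label{unit.gradient}
For each fixed $\delta \in (0,1)$, we have $|\nabla u_k|(q,-\delta k) \to 1$ as $k \to \infty$.
\end{lemma}

\pf
Let $T = \delta k$ and $t_0 = -2/\delta$. We consider the metrics $T^{-1} g(Tt)$ and the functions $T^{-1/2} u_k(\cdot,Tt)$ for $t \in [t_0,-1]$. By Theorem \ref{neck.stability}, the metrics converge to $\bar g(t)$. The functions vanish at $(q,t_0)$ and are $1$-Lipschitz in space. By Lemma \ref{existence}, their time derivatives are bounded by $C(1+(t-t_0)^{-1/2})$ on compact sets. Hence, any subsequence has a further subsequence which converges locally uniformly, and smoothly for $t>t_0$, to a solution $\bar u$ of the heat equation on the cylinder.

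Since $M$ is diffeomorphic to $\mathbb{R}^3$, the cross-sections of the necks bound compact domains. We may assume that these domains lie on the side where $z$ decreases. Fix a point $\bar x$ on the cylinder, and let $x_k \in M$ be the corresponding points. Consider a ray from $x_k$ along which $b_k$ increases with unit speed. After rescaling, these rays subconverge to a ray from $\bar x$ in the cylinder, which is necessarily parallel to the axis.

This limit points in the direction of increasing $z$. Otherwise, for large $k$, the ray from $x_k$ would travel inside the compact domain bounded by the cross-section through $x_k$, for a distance exceeding the diameter of that cross-section. To leave the domain, it would have to meet the cross-section again, and then it would not be minimizing.

Consequently, for each $s>0$, the function $\bar u(\theta,z+s,t) - \bar u(\theta,z,t) - s$ vanishes at time $t_0$, where $\theta \in S^2$. It is a bounded solution of the heat equation, so it vanishes for all $t \in [t_0,-1]$. Thus $\partial_z \bar u = 1$. Since $|\nabla u_k| \leq 1$, the lemma follows.
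\epf

Positive curvature does not allow a parallel vector field. This leads to a lower bound for the Hessian of $u_k$:

\begin{lemma}
\label{lower.bound}
Fix an integer $j \geq 1$. For $k \geq j$, let
\[S_k = \sup_{j \leq T \leq k} T^{-2/3} \, \|D^2 u_k\|_T.\]
Then the sequence $k^{1/6} S_k$ is unbounded.
\end{lemma}

\pf
Suppose that $S_k \leq Bk^{-1/6}$ for all $k \geq j$. Let $j \leq T \leq \frac{k}{2}$. On the set $B_{g(-T)}(q,c\sqrt{T}) \times [-2T,-T]$, we have $R \leq C/T$ by \eqref{near.q}, and hence $d \leq C\sqrt{T}$. Therefore $|D^2 u_k| \leq CB k^{-1/6} T^{-1/3}$ on this set. Interior estimates for \eqref{lich} yield
\begin{equation}
\label{third.derivative}
|D^3 u_k|(q,-T) \leq CB \, k^{-1/6} \, T^{-5/6}.
\end{equation}
Every solution $u$ of the heat equation satisfies the identities
\begin{align}
\Ric(\nabla u) &= \dv(D^2 u) - \nabla \tr(D^2 u), \label{ricci.identity} \\
\partial_t |\nabla u|^2 &= 2 \, \langle \dv(D^2 u),\nabla u \rangle. \label{gradient.evolution}
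\end{align}
The Ricci tensor is positive definite at the fixed point $(q,-j)$. So \eqref{third.derivative} and \eqref{ricci.identity} imply $|\nabla u_k|(q,-j) \to 0$ as $k \to \infty$. Now fix $\delta \in (0,\frac{1}{2})$, and integrate \eqref{gradient.evolution} in time at the point $q$. For large $k$, we obtain
\begin{align*}
|\nabla u_k|^2(q,-\delta k)
&\leq |\nabla u_k|^2(q,-j) + CB \, k^{-1/6} \int_j^{\delta k} T^{-5/6} \, dT \\
&\leq o(1) + CB \, \delta^{1/6}.
\end{align*}
If $\delta$ is small, this contradicts Lemma \ref{unit.gradient}.
\epf

\begin{proposition}
\label{good.scale}
For each integer $j \geq 1$, there are a number $T_j \geq j$ and a solution $f_j$ of the heat equation on $M \times [-jT_j,-1]$ with the following properties:
\begin{itemize}
\item The Hessian $h_j = D^2 f_j$ is bounded and nonnegative definite.
\item $\|h_j\|_{T_j} = 1$.
\item $\|h_j\|_{\Lambda T_j} \leq 2\Lambda^{2/3}$ for all $\Lambda \in [1,j]$.
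\end{itemize}
\end{proposition}

\pf
By Lemma \ref{lower.bound}, we can choose $k \geq j$ so that $S_k > 2C_0 (j/k)^{1/6}$. Pick $T_j \in [j,k]$ with $T_j^{-2/3} \|D^2 u_k\|_{T_j} \geq \frac{1}{2} S_k$. Then \eqref{a.priori} gives $C_0 T_j^{-1/6} > C_0 (j/k)^{1/6}$, that is, $jT_j < k$. By Lemma \ref{existence} and the definition of $S_k$, the function $f_j = u_k / \|D^2 u_k\|_{T_j}$ has the required properties.
\epf

\section{Proof of Theorem \ref{thm.soliton}}
\label{sec.proof}

Let $T_j$, $f_j$, and $h_j$ be as in Proposition \ref{good.scale}. For each $\Lambda \in [1,j]$, Proposition \ref{max.principle} gives
\begin{equation}
\label{global.bound}
\frac{|h_j|}{R} \leq C \Lambda^{2/3} \, \Big( 1+\frac{d^2}{\Lambda T_j} \Big) \quad \text{on } M \times [-\Lambda T_j,-1].
\end{equation}

\textit{Step 1:} We pass to a limit on the cylinder. Consider the metrics $T_j^{-1} g(T_j t)$ and the tensors $h_j(T_j t)$. This rescaling preserves equation \eqref{lich}, the Ricci tensor, and the ratio $|h|/R$. We apply Theorem \ref{neck.stability}, the bound \eqref{global.bound}, and interior estimates. After passing to a subsequence, the tensors converge, smoothly on compact subsets of $S^2 \times \mathbb{R} \times (-\infty,-1]$, to a nonnegative definite solution $\bar h$ of \eqref{lich}.

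On the cylinder, the squared distance from the base point is at most $z^2+2\pi^2(-t)$. Taking $\Lambda = z^2-t$ in the limit of \eqref{global.bound}, we see that $\bar h$ satisfies \eqref{growth}. By Proposition \ref{liouville}, $\bar h$ equals $\lambda$ times the Ricci tensor of the cylinder, for some constant $\lambda$.

\textit{Step 2:} We claim that
\begin{equation}
\label{norm.convergence}
\|h_j - \lambda \Ric\|_{T_j} \to 0.
\end{equation}
Fix $\Lambda \geq 1$, and consider the time slice $t=-T_j$. On the set $\{d^2 \leq \Lambda T_j\}$, the function $|h_j-\lambda \Ric|/R$ converges uniformly to $0$ by Step 1. On the set $\{d^2 \geq \Lambda T_j\}$, the bound \eqref{global.bound} and the inequality $|\Ric| \leq R$ give
\[\Big( 1+\frac{d^2}{T_j} \Big)^{-1} \, \frac{|h_j-\lambda \Ric|}{R} \leq C\Lambda^{-1/3} + |\lambda| \, \Lambda^{-1}\]
for $j \geq \Lambda$. Since $\Lambda$ is arbitrary, \eqref{norm.convergence} follows. As $\|h_j\|_{T_j}=1$, we also conclude that $\lambda \neq 0$.

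\textit{Step 3:} The tensor $h_j-\lambda \Ric$ is a bounded solution of \eqref{lich}. By Proposition \ref{max.principle},
\[\frac{|h_j-\lambda \Ric|}{R} \leq C \, \|h_j-\lambda \Ric\|_{T_j} \, \Big( 1+\frac{d^2}{T_j} \Big) \quad \text{on } M \times [-T_j,-1].\]
In view of \eqref{norm.convergence}, we have $D^2 f_j \to \lambda \Ric$ uniformly on compact subsets of the original spacetime $M \times (-\infty,-1]$. By interior estimates, the convergence is smooth.

Since $\Ric$ is positive definite, \eqref{ricci.identity} shows that $\nabla f_j$ converges smoothly on compact sets. So does $\partial_t f_j = \tr h_j$. Consequently, the functions $\lambda^{-1} (f_j - f_j(q,-1))$ converge smoothly to a function $f$ with $\partial_t f = \Delta f$ and $D^2 f = \Ric$. This proves Theorem \ref{thm.soliton}, and with it Theorem \ref{thm.main}. \qed

\appendix

\section{Background on ancient $\kappa$-solutions}
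\label{app.known}

As before, $(M,g(t))$, $t \leq -1$, is a solution as in Theorem \ref{thm.soliton}. By the soul theorem \cite{Cheeger-Gromoll}, $M$ is diffeomorphic to $\mathbb{R}^3$. We call $(x,t)$ the center of an $\varepsilon$-neck if the following holds: after rescaling so that $R(x,t)=1$, the flow on $B_{g(t)}(x,\varepsilon^{-1}) \times [t-\varepsilon^{-1},t]$ is $\varepsilon$-close in $C^{[1/\varepsilon]}$ to the corresponding part of a shrinking cylinder. Let $M_\varepsilon(t)$ be the set of all $x \in M$ for which $(x,t)$ is not such a center. We always assume that $\varepsilon$ is small.

\begin{theorem}[R.~Hamilton \cite{Hamilton2}; G.~Perelman \cite{Perelman2}, Section 1.5]
\label{derivative.estimates}
We have $0 \leq \partial_t R \leq CR^2$ and $|\nabla R| \leq CR^{3/2}$.
\end{theorem}

In particular, $\Rmax(t)$ is continuous and nondecreasing. Moreover, there is a constant $c_0>0$ such that, for every point $(x,t)$,
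\begin{equation}
\label{local.bound}
R \leq 4R(x,t) \quad \text{on } B_{g(t)}(x,c_0 R(x,t)^{-1/2}) \times (-\infty,t].
\end{equation}

\begin{theorem}[G.~Perelman \cite{Perelman1}, Corollary 11.8]
\label{necks}
For each $t$, the set $M_\varepsilon(t)$ is compact, and $R(x,t) \leq C(\varepsilon) R(y,t)$ for all $x,y \in M_\varepsilon(t)$.
\end{theorem}

The next result is the neck stability theorem, applied to a point $q$ which is the center of a sufficiently fine neck at time $-1$. Such a point exists by Theorem \ref{necks}.

\begin{theorem}[B.~Kleiner, J.~Lott \cite{Kleiner-Lott}, Theorem 6.1]
\label{neck.stability}
There is a point $q \in M$ such that, as $T \to \infty$, the pointed flows $(M,T^{-1} g(Tt),q)$, $t \leq -1$, converge in the smooth Cheeger-Gromov sense to $S^2 \times \mathbb{R}$ with the metrics $(-2t) \, g_{S^2} + dz \otimes dz$ and a base point in $\{z=0\}$.
\end{theorem}

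\begin{lemma}[G.~Perelman \cite{Perelman1}, Lemma 8.3(a)]
\label{distance}
If $\Ric \leq 2Kg$ on $B_{g(t)}(q,r)$ at time $t$, then $(\partial_t-\Delta) d \geq -\frac{4}{3} Kr - 2r^{-1}$ in the barrier sense at time $t$ outside this ball.
\end{lemma}

The following complement to Theorem \ref{necks} is well known (cf.\ \cite{Morgan-Tian}, Chapter 2, and \cite{Brendle2}, Appendix A). We prove it here.

\begin{proposition}
\label{cap.curvature}
We have $\Rmax(t) \leq C(\varepsilon) R(x,t)$ for all $x \in M_\varepsilon(t)$.
\end{proposition}

\pf
We fix $t$ and omit it from the notation. Choose $y$ with $R(y) \geq \frac{1}{2} \Rmax$. By Theorem \ref{necks}, it suffices to find one point $x \in M_\varepsilon$ with $R(y) \leq CR(x)$. We may therefore assume that $y$ is the center of an $\varepsilon$-neck. The cross-section $\Sigma$ through $y$ has area at most $CR(y)^{-1}$, and $R \geq \frac{1}{2} R(y)$ on $\Sigma$. By Alexander's theorem, $\Sigma$ bounds a three-ball $\Omega$.

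At the center of an $\varepsilon$-neck, the smallest Ricci eigenvalue is simple. Along $\Sigma$, its eigenspace is transversal to $\Sigma$. By the Poincar\'e-Hopf theorem, a ball carries no line field which is transversal to its boundary. Hence $\Omega$ contains a point $x \in M_\varepsilon$.

If $R(y) \leq 8R(x)$, we are done. Otherwise, let $r = c_0 R(x)^{-1/2}$. By \eqref{local.bound}, the ball $B(x,r)$ is disjoint from $\Sigma$, so it lies in $\Omega$. Let $b$ be a Busemann function. Then $b$ is weakly subharmonic, and $|\nabla b|=1$ almost everywhere. We test the inequality $\Delta b \geq 0$ with the function $\phi = \min\{\max\{b-b(x)+r,0\},2r\}$, cut off near $\partial\Omega$. This gives
\[\operatorname{vol} B(x,r) \leq \int_\Omega \langle \nabla \phi,\nabla b \rangle \leq 2r \operatorname{area}(\Sigma) \leq Cr R(y)^{-1}.\]
By noncollapsing, the left hand side is at least $cr^3$. Thus $R(y) \leq CR(x)$.
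\epf

\section{The Anderson-Chow estimate for nonnegative curvature}
\label{app.ac}

On any Ricci flow, a solution of \eqref{lich} satisfies $(\partial_t-\Delta)|h|^2 = -2|Dh|^2 + 4R_{ijkl} \, h^{ik} h^{jl}$. By Kato's inequality,
\begin{equation}
\label{kato}
(\partial_t-\Delta)|h| \leq 2 \, |h|^{-1} R_{ijkl} \, h^{ik} h^{jl} \quad \text{wherever } h \neq 0.
\end{equation}

\begin{theorem}[G.~Anderson, B.~Chow \cite{Anderson-Chow}]
\label{anderson.chow}
Let $h$ solve \eqref{lich} on a three-dimensional Ricci flow with nonnegative sectional curvature and $R>0$. Then $P(|h|/R) \leq 0$ wherever $h \neq 0$.
\end{theorem}

\pf
By \eqref{conjugation} and \eqref{kato}, it suffices to show that
\[R_{ijkl} \, h^{ik} h^{jl} \leq \frac{|\Ric|^2}{R} \, |h|^2.\]
Choose an orthonormal basis in which $h$ is diagonal, and let $Q$ be the symmetric $3 \times 3$ matrix with entries $Q_{ij} = R_{ijij}$. The left hand side equals $\sum_{i,j} Q_{ij} h_{ii} h_{jj}$. It is therefore at most $\mu |h|^2$, where $\mu \geq 0$ is the largest eigenvalue of $Q$.

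Since $\tr Q = 0$ and $\det Q = 2Q_{12} Q_{23} Q_{31} \geq 0$, the other two eigenvalues of $Q$ are nonpositive. Hence $Q^2 \geq \mu Q$. Evaluating this inequality on the vector $e=(1,1,1)$, we obtain
\[|\Ric|^2 \geq \sum_i \Ric_{ii}^2 = |Qe|^2 \geq \mu \, \langle Qe,e \rangle = \mu R,\]
as required.
\epf

\end{document}
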